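# Entanglement Distillation for Two Terminals: Separable Operations and Additional Rounds Both Increase the Rate

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider two terminals that share many copies of a mixed quantum state, and ask how the largest rate of entanglement distillation depends on the operations allowed. We give a state from which separable operations distill at a strictly higher rate than local operations with unlimited two-way communication. For every $r$, we also give a state for which $r$ messages yield a strictly higher rate than $r-1$ messages, and a classical source whose secret key capacity has the same property.

## I. Introduction

Suppose that terminals $\mathcal X$ and $\mathcal Y$ share $n$ copies of a bipartite quantum state $\rho$. They wish to convert these into as many nearly perfect maximally entangled qubit pairs (ebits) as possible, using local operations and classical communication (LOCC). The largest rate is the distillable entanglement of $\rho$ [2]. As interactive protocols are hard to analyze, LOCC is often relaxed to the separable operations, or further to the positive partial transpose (PPT) operations. Each class has its own distillation rate [3]. Two basic questions have, to our knowledge, remained open. Is the rate under separable operations ever larger than under LOCC? Does some fixed number of messages always attain the LOCC rate?

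Separable operations are known to outperform LOCC in single-copy tasks [4], [5], [6]. For asymptotic rates, the recent construction of bound entanglement with negative partial transpose [7], together with [8], separates PPT operations from LOCC. Those states, however, are undistillable by separable operations as well. Upper bounds that hold for PPT operations, such as [9], [10], also cannot distinguish LOCC from separable operations.

As for interaction, two-way distillation can outperform one-way distillation [2]. The work closest to ours is by Chitambar and Hsieh [11]. They used maximal common functions to construct states and sources that need $r$ rounds for the *exact* conversion of *one copy* into an ebit or a secret bit. Their proof rests on exact preservation of a rank and gives no bound on rates. For secret key rates, interaction is known to help [12], [13], and separations between many rounds are known when the communication rate is limited [14].

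Our main technical result is an upper bound on distillation that answers the first question affirmatively and the second negatively. It allows joint processing of all copies and messages of any length.

The idea comes from the private key bounds of Ye and Narayan [1]. These are governed by a random variable (rv) that obeys two Markov conditions, and which therefore depends on the source only through a maximal common function (see also [15, Problem 16.25]). Our states are mixtures of maximally entangled states with a hidden label $Z$. A message depends only on its sender's data, which is one Markov condition. It destroys no entanglement only if it depends on these data through $Z$ alone, which is a second. A lossless message can thus disclose only a common function of the sender's data and $Z$. We prove a form of this statement that survives block processing and arbitrarily many messages.

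## II. Statement of Results

All alphabets and dimensions are finite, and logarithms are to the base 2. In a *protocol* for $\rho^{\otimes n}$, the terminals take turns applying a local instrument and announcing its outcome. Either terminal may begin, and each instrument may depend on the earlier messages. Finally, each terminal applies a local channel with an $M$-dimensional output. The *fidelity* $\varphi$ is the expectation, in the output state, of the projector onto
$$|\Phi_M\rangle=M^{-1/2}\sum_{l=1}^M|l\rangle|l\rangle .$$

Following [2], [3], a rate $R$ is *achievable* if there are protocols with $\varphi\to1$ and $\frac1n\log M\to R$. We write $E_{\rm LOCC}(\rho)$ for the supremum of achievable rates when the number of messages is arbitrary and may grow with $n$. We write $E_r(\rho)$ when at most $r$ messages are allowed. We write $E_{\rm SEP}(\rho)$ when all separable operations are allowed, i.e., all trace-preserving maps with product Kraus operators. Clearly $E_r\le E_{r+1}\le E_{\rm LOCC}\le E_{\rm SEP}$.

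We use the following family of states. For bits $c,j,\theta$, let $[c,j]_\theta$ equal $(c,j)$ if $\theta=0$ and $(j,c)$ if $\theta=1$. Let $s$ range over a finite set $\mathcal S$, and $u$ over a set of size $d/2$. Let $x_0(s,u)$ and $y_0(s,\theta,u)$ be maps into finite sets, both one-to-one in $u$. For $z=(s,\theta,j)$ and $k=(u,c)$, put
$$x(z,k)=\big(x_0(s,u),[c,j]_\theta\big),\qquad y(z,k)=\big(y_0(s,\theta,u),c\big),$$
$$|\psi_z\rangle=\frac1{\sqrt d}\sum_k|x(z,k)\rangle|y(z,k)\rangle,\qquad \rho=\frac1{4|\mathcal S|}\sum_z|\psi_z\rangle\langle\psi_z| . \tag{1}$$
Thus $\mathcal X$ holds a two-qubit *box* containing half of an ebit and a bit $j$, in an order determined by $\theta$.

Let $\mathsf X_z$ and $\mathsf Y_z$ be the ranges of $x(z,\cdot)$ and $y(z,\cdot)$. The *associated source* is the triple $T=(X,Y,Z)$ in which $Z=(S,\Theta,J)$ is uniform and, given $Z=z$, the rvs $X$ and $Y$ are independent and uniform on $\mathsf X_z$ and $\mathsf Y_z$. Its probability mass function (pmf) is denoted by $p$.

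For functions $U,V$ of $T$, the *maximal common function* ${\rm mcf}(U,V)$ is the connected component containing $(U,V)$ in the bipartite graph of pairs of positive probability. Every function of $T$ that is computable from $U$ and also from $V$ is a function of ${\rm mcf}(U,V)$.

**Theorem 1** (*Upper bound*): Let $\rho$ be as in (1), and consider either of two cases.

(a) Both ${\rm mcf}(X,Z)$ and ${\rm mcf}(Y,Z)$ are constant. All protocols are admitted.

(b) For some $r\ge1$ there are functions $G_0,\dots,G_{r-1}$ of $S$, with $G_0$ constant and each a function of the next, such that
$${\rm mcf}\big((V_t,G_t),Z\big)=G_t,\qquad 0\le t\le r-1,$$
where $V_t=X$ if $r-1-t$ is even and $V_t=Y$ otherwise. Protocols with at most $r-1$ messages are admitted.

In each case there is a $\delta>0$ such that, for all large $n$, every admitted protocol satisfies
$$\varphi M\le 2^{n(\log d-\delta)} . \tag{2}$$

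**Theorem 2** (*Separable operations versus LOCC*): There is a state $\rho$ on $\mathbb C^{20}\otimes\mathbb C^{18}$ with
$$E_{\rm LOCC}(\rho)<E_{\rm SEP}(\rho)=2 .$$

**Theorem 3** (*Number of messages*): For every $r\ge1$ there is a state $\rho_r$ of $3r+1$ qubits with
$$E_{r-1}(\rho_r)<E_r(\rho_r)=E_{\rm LOCC}(\rho_r)=r .$$

The last result is classical. The terminals and an eavesdropper observe, respectively, the components $X^n,Y^n,Z^n$ of a memoryless source. Using private randomization and public communication $\mathbf F$, the terminals compute $K_{\mathcal X}$ and $K_{\mathcal Y}$ in a common set $\mathcal K$. We require
$$\Pr\{K_{\mathcal X}\ne K_{\mathcal Y}\}\to0,\qquad I(K_{\mathcal X}\wedge \mathbf F,Z^n)=o(n),\qquad \log|\mathcal K|-H(K_{\mathcal X})=o(n).$$
The *secret key capacity* $C$ is the largest limit of $\frac1nH(K_{\mathcal X})$. We write $C_r$ when at most $r$ messages are allowed.

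**Theorem 4** (*Secret keys*): For every $r\ge1$ there is a finite source with $C_{r-1}<C_r=C=r$.

*Remarks.* (i) By (2), the fidelity decays exponentially at rates above $\log d-\delta$. For fixed $n$ and $M$, the bound also holds for limits of admitted protocols.

(ii) We do not determine the sizes of the gaps. The state in Theorem 3 depends on $r$, and we do not decide whether one finite-dimensional state can have $E_r<E_{\rm LOCC}$ for all $r$.

## III. Proofs

Section A shows, for one letter of the associated source, that communication revealing little beyond $Z$ also reveals little beyond $S$. Section B shows that distillation at a rate near $\log d$ yields communication that reveals little beyond $Z^n$, yet reveals a constant fraction of $\Theta^n$ given $S^n$. Section C shows that these facts are incompatible. Constants in $O(\cdot)$ depend only on $p$ and, in case (b), on $r$.

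### A. Approximate double Markov conditions

For a real function $h$ of $T$, let $\|h\|=\mathbb E|h|$. Expectations in this subsection are under $p$.

**Lemma 1:** For every pmf $p$ on a finite set there is a constant $\kappa$ such that, for all $h$ and all functions $U,V$ of $T$,
$$\|h-\mathbb E[h\mid{\rm mcf}(U,V)]\|\le\kappa\big(\|h-\mathbb E[h|U]\|+\|h-\mathbb E[h|V]\|\big).$$

*Proof:* Both sides are seminorms on a finite-dimensional space. If the right side vanishes, then $h$ is a common function of $U$ and $V$, and the left side vanishes too. This gives a constant for each pair $U,V$, and there are only finitely many pairs up to relabeling. ∎

Let $P$ be a joint pmf of an rv $W$ and of $T$. Its $T$-marginal must lie in the support of $p$, but need not equal $p$. Put $h_w(\tau)=P(w,\tau)/p(\tau)$ and
$$e(W|U)=\sum_w\|h_w-\mathbb E[h_w|U]\| .$$
This is the $\ell_1$ distance between $P$ and $P_{WU}\,p_{T|U}$. Lemma 1 gives
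$$e(W|{\rm mcf}(U,V))\le\kappa\big(e(W|U)+e(W|V)\big). \tag{3}$$
The definition, the triangle inequality and Pinsker's inequality give the following properties. Conditional divergences are always averaged over the conditioning rvs.

- (E1) If $U$ is a function of $U'$, then $e(W|U')\le2e(W|U)$.
- (E2) If $W'$ is a function of $W$, then $e(W'|U)\le e(W|U)$.
- (E3) If $W'$ is generated from $(W,U)$ by a channel, then $e(W,W'|U)=e(W|U)$.
- (E4) Changing $P$ by $\varepsilon$ in $\ell_1$ changes $e(W|U)$ by at most $2\varepsilon$.
- (E5) $e(W|U)^2\le 2D(P_{T|UW}\|p_{T|U})$.

In a *classical communication*, each message is drawn from a pmf that depends only on the sender's observation and on what is already public. We call it *admitted* without restriction in case (a). In case (b), it must consist of messages $F_0,\dots,F_{r-1}$, with $F_t$ sent by the terminal observing $V_t$.

**Lemma 2:** Let $T\sim p$, and let $W$ consist of a public rv $\Omega$ independent of $T$, followed by an admitted classical communication. Then $e(W|S)=O(e(W|Z))$.

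This is a quantitative form of Kushilevitz's obstruction to private computation [16]. Stopping arguments like the one below appear in [4], [6], [17].

*Proof:* In case (b), let $W_t=(\Omega,F_0,\dots,F_t)$. Let $W_{-1}=\Omega$ and let $G_{-1}$ be constant, so that $e(W_{-1}|G_{-1})=0$. By (E3) and (E1),
$$e(W_t|V_t,G_t)=e(W_{t-1}|V_t,G_t)\le2e(W_{t-1}|G_{t-1}).$$
Hence, by (3) and (E2),
$$e(W_t|G_t)\le\kappa\big(2e(W_{t-1}|G_{t-1})+e(W|Z)\big).$$
Iterate, and use $e(W|S)\le2e(W|G_{r-1})$.

In case (a), a *node* $v$ is a value of $\Omega$ together with a partial transcript. Its probability given $T$ factors as $h_v=\alpha_v(X)\beta_v(Y)$, with nonnegative factors. Both factors are initially constant, and each message changes only one of them. Also, $h_v$ is the sum of $h_w$ over the complete transcripts $w$ extending $v$.

Let $\epsilon_v=\|h_v-\mathbb E[h_v|Z]\|$. Since $X$ and $Y$ are independent given $Z$,
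$$\mathbb E\big[h_v-\mathbb E[h_v|Z]\,\big|\,X,Z\big]=\big(\alpha_v-\mathbb E[\alpha_v|Z]\big)\,\mathbb E[\beta_v|Z].$$
Lemma 1, applied to $\alpha_v$ with $(U,V)=(X,Z)$, therefore gives $(\min\beta_v)\|\alpha_v-\mathbb E\alpha_v\|\le\kappa\epsilon_v$. Write ${\rm osc}=\max-\min$ and $\kappa'=\kappa/\min p$, with all extrema over the support. Using symmetry,
$$(\min\beta_v)\,{\rm osc}\,\alpha_v\le\kappa'\epsilon_v,\qquad(\min\alpha_v)\,{\rm osc}\,\beta_v\le\kappa'\epsilon_v. \tag{4}$$

Call a factor *flat* if its maximum is at most twice its minimum. Stop each transcript at the first node with a factor that is not flat, or at its end if there is no such node. A stopping node $v$ is of one of two kinds.

- Exactly one factor, say $\alpha_v$, is not flat. Then ${\rm osc}\,\alpha_v\ge\frac12\max\alpha_v$ and $\min\beta_v\ge\frac12\max\beta_v$, so (4) gives $\max h_v\le4\kappa'\epsilon_v$. The sum of $\|h_w-\mathbb Eh_w\|$ over the complete transcripts extending $v$ is at most $2\mathbb Eh_v\le8\kappa'\epsilon_v$.
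- Both factors are flat. Then $v$ is a complete transcript, and (4) gives
$$\|h_v-\mathbb Eh_v\|\le(\max\beta_v)\,{\rm osc}\,\alpha_v+(\max\alpha_v)\,{\rm osc}\,\beta_v\le4\kappa'\epsilon_v .$$

By (E2), the sum of $\epsilon_v$ over the stopping nodes is at most $e(W|Z)$. Hence $e(W|{\rm const})\le8\kappa'e(W|Z)$, and (E1) completes the proof. The constant does not depend on the number of messages. ∎

### B. From distillation to classical communication

**Lemma 3:** Given an admitted protocol with $\varphi>0$, put
$$\Delta=\log\frac{4d^n}{\varphi M}.$$
There is an admitted classical communication $\mathbf F$ for $T^n\sim p^n$, with joint pmf $Q$, and another pmf $P$ of $(T^n,\mathbf F)$, such that:

(i) $D(P\|Q)\le\Delta$;

(ii) under $P$, the rvs $X^n$ and $Y^n$ are independent given $(Z^n,\mathbf F)$, and
$$H(X^n|Z^n,\mathbf F)=H(Y^n|Z^n,\mathbf F)\ge n\log d-\Delta;$$

(iii) under $P$, $H(\Theta^n|S^n,\mathbf F)\le0.8n+1.5\Delta$.

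*Proof:* Here $x,y,z,s,\theta,j,u,k$ denote $n$-sequences, $p$ stands for $p^n$, and $N=d^n$. The Hilbert–Schmidt norm is $\|\cdot\|_2$.

*Step 1: The pmf $Q$.* Let the terminals retain everything they would discard, so that each message corresponds to one Kraus operator. At the end, let $\mathcal X$ measure everything except its output in an orthonormal basis and announce the result. This does not change the output state. If $\mathcal X$ sent the last message, merge the announcement with it. In case (b) there are now at most $r$ alternating messages, the last from $\mathcal X$, and we prepend constant messages to obtain exactly $r$.

The protocol now has Kraus operators $K_f\otimes L_{f,g}$, each factor mapping into $\mathbb C^M$. Here $f$ is the transcript, and $g$ indexes a basis of the system discarded by $\mathcal Y$. Put
$$a_f(x)=\|K_f|x\rangle\|^2,\qquad b_f(y)=\sum_g\|L_{f,g}|y\rangle\|^2 .$$
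On input $|x\rangle|y\rangle$, the state given any partial transcript is a product state. The pmf of the next message depends only on the sender's input and the earlier messages. Thus $Q(f|x,y)=a_f(x)b_f(y)$ is an admitted classical communication.

*Step 2: Removing large singular values.* Fix $(s,f)$, and let $K=K_{s,f}$ be the restriction of $K_f$ to
$${\rm span}\{|x_0(s,u)\rangle\}_u\otimes(\mathbb C^2\otimes\mathbb C^2)^{\otimes n}. \tag{5}$$
The first factor has dimension $N2^{-n}$. This space contains $|x(z,k)\rangle$ for all $\theta,j,k$.

Let $\Pi$ project onto the eigenvectors of $KK^\dagger$ with eigenvalue larger than $4\|K\|_2^2/(\varphi M)$, and put $K'=K'_{s,f}=(I-\Pi)K$. Then ${\rm rank}\,\Pi\le\varphi M/4$. Therefore, for every vector $v$,
$$|\langle\Phi_M|\Pi\otimes I|v\rangle|^2\le\frac\varphi4\|v\|^2 .$$
Define
$$\omega(z,f)=p(z)\sum_g\big|\langle\Phi_M|K'_{s,f}\otimes L_{f,g}|\psi_z\rangle\big|^2,\qquad\varphi'=\sum_{z,f}\omega(z,f).$$
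The triangle inequality in $\ell_2$ and trace preservation give $\sqrt\varphi\le\sqrt{\varphi'}+\sqrt{\varphi/4}$. So $\varphi'\ge\varphi/4$. Set $P(z,f)=\omega(z,f)/\varphi'$.

*Step 3: Proof of (i) and (ii).* Fix $(z,f)$ with $P(z,f)>0$, and abbreviate $a_k=a_f(x(z,k))$ and $b_k=b_f(y(z,k))$. We have
$$\langle\Phi_M|K'\otimes L_{f,g}|\psi_z\rangle=\frac1{\sqrt{MN}}\sum_k\big(K'|x(z,k)\rangle\big)^{\mathsf T}\big(L_{f,g}|y(z,k)\rangle\big). \tag{6}$$
Take the $\ell_2$ norm over $g$, and apply the triangle and Cauchy–Schwarz inequalities. Since $\|K'|x\rangle\|\le\|K_f|x\rangle\|$, we obtain
$$P(z,f)\le2^\Delta\,\frac{p(z)}{N^2}\Big(\sum_k\sqrt{a_kb_k}\Big)^2 .$$
Let $\pi$ be the pmf proportional to $\sqrt{a_kb_k}$. Then, for every $k$,
$$P(z,f)\,\pi(k)^2\le2^\Delta\,\frac{p(z)a_kb_k}{N^2}. \tag{7}$$

Extend $P$ as follows. Given $(z,f)$, draw $k$ and $k'$ independently from $\pi$, and set $X^n=x(z,k)$ and $Y^n=y(z,k')$. The $Q$-probability of this outcome is $p(z)a_kb_{k'}/N^2$. Since $k$ and $k'$ have the same conditional pmf, (7) gives
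$$D(P\|Q)=\mathbb E_P\log\frac{P(z,f)\pi(k)\pi(k')N^2}{p(z)a_kb_{k'}}=\mathbb E_P\log\frac{P(z,f)\pi(k)^2N^2}{p(z)a_kb_k}\le\Delta .$$
This is (i). Next, $p(z)a_kb_k/N$ is a pmf on triples $(z,k,f)$. Nonnegativity of divergence and (7) give
$$0\le\mathbb E_P\log\frac{P(z,f)\pi(k)N}{p(z)a_kb_k}\le\Delta-\log N+\mathbb E_P\log\frac1{\pi(k)} .$$
The last expectation equals each of the entropies in (ii), which proves (ii).

*Step 4: Proof of (iii).* Fix $(s,f)$ with $K\ne0$. Let $\sigma$ be the partial trace of $K'^\dagger K'/\|K\|_2^2$ over the first factor in (5). It is a positive operator on $2n$ qubits and does not depend on $\theta$. By Step 2,
$${\rm tr}\,\sigma\le1,\qquad\sigma\le N2^{-n}\frac4{\varphi M}\,I=2^{\Delta-n}I .$$
Hence $\|\sigma\|_2^2\le2^{\Delta-n}$.

Each $\theta$ selects the $n$ qubits that carry $j$. Let $\sigma_\theta$ be the marginal of $\sigma$ on these qubits, and let $\lambda(s,\theta,f)$ be its largest eigenvalue. For fixed $\theta$, the sum in (6) equals $\xi_j^{\mathsf T}\zeta_g$, where
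$$\xi_j=\big(K'|x(z,k)\rangle\big)_k,\qquad\zeta_g=\big(L_{f,g}|y(z,k)\rangle\big)_k .$$
The vector $\zeta_g$ does not depend on $j$, and the Gram matrix of the $\xi_j$ is $\|K\|_2^2\sigma_\theta$. Therefore
$$\sum_{j,g}|\xi_j^{\mathsf T}\zeta_g|^2\le\lambda(s,\theta,f)\,\|K\|_2^2\sum_kb_k .$$
On the other hand, as $(j,k)$ varies, the vectors $|x(z,k)\rangle$ form an orthonormal basis of (5). So
$$Q(s,\theta,f)=p(s,\theta)\,2^{-n}N^{-2}\,\|K\|_2^2\sum_kb_k .$$
It follows that $P(s,\theta,f)\le2^\Delta\lambda(s,\theta,f)\,Q(s,\theta,f)$. Nonnegativity of divergence gives
$$\mathbb E_P\log\lambda\ge-\Delta. \tag{8}$$

We now bound the average of $\lambda$ over $\theta$ by overlaps of projectors, in the spirit of [18]. Let $\Lambda_\theta$ be the projector onto a top eigenvector of $\sigma_\theta$, tensored with the identity on the other $n$ qubits. Suppose $\theta$ and $\theta'$ differ in $l$ places. Then both projectors act as the identity on $n-l$ common qubits. After tracing out the qubits on which only one of the two eigenvectors lives, ${\rm tr}\,\Lambda_\theta\Lambda_{\theta'}$ becomes $2^{n-l}$ times the trace of a product of two density operators. Hence it is at most $2^{n-l}$.

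The average $\bar\Lambda=2^{-n}\sum_\theta\Lambda_\theta$ thus satisfies $\|\bar\Lambda\|_2^2\le2^n(3/4)^n$, and
$$2^{-n}\sum_\theta\lambda(s,\theta,f)={\rm tr}\,\sigma\bar\Lambda\le\|\sigma\|_2\|\bar\Lambda\|_2\le2^{\Delta/2}(3/4)^{n/2}.$$
By Jensen's inequality,
$$H(\Theta^n|S^n,\mathbf F)+\mathbb E_P\log\lambda=\mathbb E_P\log\frac{\lambda(s,\theta,f)}{P(\theta|s,f)}\le n+\frac\Delta2-\frac n2\log\frac43 .$$
Since $\frac12\log\frac43>0.2$, this and (8) prove (iii). ∎

### C. Reduction to one letter

Under $P$ the source need not be memoryless, and the messages need not satisfy their Markov conditions. We repair both defects on one random coordinate. This follows the change of measure method of [19]. The randomly sized sets of private coordinates are adapted from the direct product arguments of [20].

**Lemma 4:** Let $P$ and $Q$ be as in Lemma 3, and let $1\le m<n/2$. Then, under $P$,
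$$H(\Theta^n|S^n,\mathbf F)\ge(n-2m)\Big(1-O\big(\sqrt{\Delta/m}\big)\Big)-2m\log|\mathcal S| .$$

*Proof:* Information quantities are under $P$. Put $\eta=\Delta/m$, and let $F^t$ denote the messages up to and including $F_t$.

*Step 1: A bound summed over all messages.* For disjoint $A,B\subset\{1,\dots,n\}$, let
$$R=R_{A,B}=\big(Y_A,X_B,T_{(A\cup B)^c}\big).$$
By the chain rule, $D(P\|Q)$ is $D(P_{T^n}\|p^n)$ plus one conditional divergence for each message. Under $p^n$, the rvs $T_A$ and $T_B$ are independent given $R$. So the first term is at least
$$I(T_A\wedge T_B|R)+D(P_{T_A|R}\|p_{T_A|Y_A})+D(P_{T_B|R}\|p_{T_B|X_B}).$$
Suppose $\mathcal X$ sends $F_t$. Since $X^n$ is a function of $(T_A,R)$, the term for this message is at least
$$I(F_t\wedge T_B|T_A,R,F^{t-1})=I(F_t\wedge T_B|R,F^{t-1})+I(T_A\wedge T_B|R,F^t)-I(T_A\wedge T_B|R,F^{t-1}).$$
The symmetric bound holds for messages from $\mathcal Y$. On summing over all messages, the differences telescope. Dropping nonnegative terms and using (i), we get
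$$D(P_{T_B|R}\|p_{T_B|X_B})+\sum_{t:\,\mathcal X\text{ sends}}I(F_t\wedge T_B|R,F^{t-1})\le\Delta, \tag{9}$$
and likewise with the terminals interchanged.

*Step 2: One coordinate.* Independently of $(T^n,\mathbf F)$, choose two sizes independently and uniformly from $\{0,\dots,m-1\}$. Choose disjoint sets $A,B$ of these sizes and an index $i\notin A\cup B$, all uniformly. Put
$$T=(X,Y,Z)=T_i,\qquad\Omega=\big(A,B,i,Y_A,X_B,T_{(A\cup B\cup\{i\})^c}\big),\qquad W=(\Omega,\mathbf F).$$
Given $A,B,i$, the pair $(\Omega,X)$ is equivalent to $R_{A,B\cup\{i\}}$.

Apply (9) to $A$ and a uniformly random ordered set $\{l_1,\dots,l_m\}$ disjoint from $A$. Expand both terms by the chain rule in this order. The $q$th summand concerns $T_{l_q}$ conditioned on $R_{A,\{l_q,\dots,l_m\}}$. For uniform $q$, the triple $(A,\{l_{q+1},\dots,l_m\},l_q)$ has the same distribution as $(A,B,i)$. Hence
$$D(P_{T|X\Omega}\|p_{T|X})+\sum_{t:\,\mathcal X\text{ sends}}I(F_t\wedge T|X,\Omega,F^{t-1})\le\eta, \tag{10}$$
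and likewise with $Y$ and $\mathcal Y$.

A common function of $X$ and $Y$ is constant on each rectangle $\mathsf X_z\times\mathsf Y_z$, so it is also a function of $Z$. It is therefore constant, by (a) or by (b) with $t=0$. Now (10), (E5) and (3) give
$$\|P_{T\Omega}-p\,P_\Omega\|_1=O(\sqrt\eta). \tag{11}$$

Define a pmf $P^\circ$ of $(T,W)$ by drawing $T\sim p$ and $\Omega\sim P_\Omega$ independently, and then drawing each $F_t$ from $P_{F_t|X\Omega F^{t-1}}$ or $P_{F_t|Y\Omega F^{t-1}}$, according to its sender. These kernels are chosen arbitrarily on null events. The result is an admitted classical communication for one letter.

If the same kernels are instead started from $P_{T\Omega}$, the divergence of $P_{TW}$ from the resulting pmf is the sum of the mutual informations in (10) and its counterpart. This is at most $2\eta$. Pinsker's inequality and (11) yield
$$\|P_{TW}-P^\circ\|_1=O(\sqrt\eta), \tag{12}$$
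regardless of the number of messages.

*Step 3: The second Markov condition.* Fix $A,B,i$. Adding conditioning and using the independence in (ii),
$$H(X_i,Y_i|Z_i,W)\ge H\big(X_i|Z^n,\mathbf F,X_{(A\cup\{i\})^c}\big)+H\big(Y_i|Z^n,\mathbf F,Y_{(B\cup\{i\})^c}\big).$$
Expand $H(X^n|Z^n,\mathbf F)$ by the chain rule in a uniformly random order. Each term is at most $\log d$, and by (ii) the shortfalls from $\log d$ sum to at most $\Delta$. The first entropy on the right, averaged over $A$ and $i$, is the mean of the last $m$ terms. It is therefore at least $\log d-\eta$. The same holds for the second entropy. Consequently
$$D(P_{T|ZW}\|p_{T|Z})=2\log d-H(X,Y|Z,W)\le2\eta .$$

By (E5), $e(W|Z)=O(\sqrt\eta)$ under $P$. By (12) and (E4), the same holds under $P^\circ$. Lemma 2 gives $e(W|S)=O(\sqrt\eta)$ under $P^\circ$, and hence again under $P$. Under $p$, the bit $\Theta$ is uniform given $S$. Since the binary entropy of $q$ is at least $1-|2q-1|$,
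$$H(\Theta_i|S_i,W)\ge1-e(W|S)=1-O(\sqrt\eta). \tag{13}$$

*Step 4: Return to $n$ letters.* For any set $\mathcal I$ of $n-2m$ coordinates,
$$H(\Theta^n|S^n,\mathbf F)+2m\log|\mathcal S|\ge H(\Theta_{\mathcal I}|S_{\mathcal I},\mathbf F)\ge\sum_{l\in\mathcal I}H\big(\Theta_l|S_l,T_{\mathcal I\setminus\{l\}},\mathbf F\big).$$
Average over $\mathcal I$. The rv $\Omega$ contains the source letters on a uniformly random set of more than $n-2m$ coordinates other than $i$. So the average summand is at least the left side of (13). ∎

**Proof of Theorem 1:** Assume $\varphi>0$. Choose $\gamma>0$ with $2\gamma(1+\log|\mathcal S|)\le0.1$, and take $m=\lfloor\gamma n\rfloor$. For large $n$, Lemma 3(iii) and Lemma 4 give
$$0.1\le1.5\,\frac\Delta n+O\Big(\sqrt{\frac{\Delta}{\gamma n}}\Big).$$
Hence $\Delta\ge2\delta n$ for some $\delta>0$ independent of $n$ and of the protocol. Since $\varphi M=4d^n2^{-\Delta}$, inequality (2) follows for large $n$. ∎

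### D. The examples

Product Kraus operators do not increase Schmidt rank, and a unit vector of Schmidt rank at most $d^n$ has squared overlap at most $d^n/M$ with $\Phi_M$. Hence every state in (1) satisfies
$$E_{\rm SEP}(\rho)\le\log d. \tag{14}$$
We regard $\{0,1\}^2$ as the vertices of a square. As $(\theta,j)$ varies, the sets $\{[0,j]_\theta,[1,j]_\theta\}$ are its four sides. Their intersection graph is connected.

**Proof of Theorem 2:** Take $\mathcal S=\{0,1,2,3\}$, $d=4$, $u\in\{0,1\}$, and
$$x_0(s,u)=s+u,\qquad y_0(s,\theta,u)=\nu(s,\theta)+u,$$
with integer addition and with $\nu$ given by the table.

| $\nu$ | 0 | 1 | 2 | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|---|---|---|
| $s$ | 2 | 0 | 2 | 0 | 3 | 1 | 3 | 1 |
| $\theta$ | 0 | 0 | 1 | 1 | 0 | 0 | 1 | 1 |

The local dimensions are $5\cdot4=20$ and $9\cdot2=18$.

In adjacent columns, the values of $s$ differ by at least 2. So the eight rectangles $\{s,s+1\}\times\{\nu,\nu+1\}$ are disjoint. Together with the remaining single cells of the $5\times9$ grid, they define a measurement by product projectors. This measurement reveals $(s,\theta)$ and leaves $\psi_z$ unchanged. Local operations depending on its outcome then produce $\Phi_4$ exactly. The composite map is separable, so (14) gives $E_{\rm SEP}(\rho)=2$.

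Each $\mathsf X_z$ is the product of $\{s,s+1\}$ with a side of the square, and $\mathsf Y_z=\{\nu,\nu+1\}\times\{0,1\}$. Both families have connected intersection graphs. Thus ${\rm mcf}(X,Z)$ and ${\rm mcf}(Y,Z)$ are constant, and Theorem 1(a) gives $E_{\rm LOCC}(\rho)\le2-\delta$. ∎

**Proof of Theorem 3:** As in [11], the state is arranged so that each announcement creates the next common function. Take independent uniform bits $\theta_1,\dots,\theta_{r+1}$ and $r$ ebits, with basis labels $c_1,\dots,c_r$. For $1\le t\le r$, *box $t$* consists of two qubits with contents $[c_t,\theta_{t+1}]_{\theta_t}$. It belongs to $\mathcal X$ if $r-t$ is even, and to $\mathcal Y$ otherwise. The opposite terminal holds the other half of ebit $t$. The terminal that does not hold box 1 also holds $|\theta_1\rangle$.

The resulting state $\rho_r$ has the form (1), with
$$S=(\theta_1,\dots,\theta_{r-1}),\quad\Theta=\theta_r,\quad J=\theta_{r+1},\quad u=(c_1,\dots,c_{r-1}),\quad c=c_r,\quad d=2^r .$$
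Indeed, the registers of $\mathcal X$ other than box $r$ involve neither $\theta_r$ nor $\theta_{r+1}$, and those of $\mathcal Y$ do not involve $\theta_{r+1}$.

For achievability, let the first message be $\theta_1$. For $2\le t\le r$, the holder of box $t-1$ uses $\theta_{t-1}$ to locate the qubit carrying $\theta_t$, measures it, and announces the result. After these $r$ messages, all $r$ ebits are located and undisturbed. With (14), this gives $E_r=E_{\rm LOCC}=r$.

For the converse, put $G_t=(\theta_1,\dots,\theta_t)$. The rv $V_t$ is the observation of the holder of box $t+1$. Fix $G_t$. The set of possible values of $V_t$ given $Z$ is then the product of a fixed set with one side of the square for each of the boxes $t+1,t+3,\dots$. These sides are specified by the disjoint pairs $(\theta_{t+1},\theta_{t+2}),(\theta_{t+3},\theta_{t+4}),\dots$.

Replacing one side by an adjacent side, or changing a remaining bit that lies in no pair, gives a set that intersects the previous one. Such moves connect all values of $Z$ with the given $G_t$. Hence ${\rm mcf}((V_t,G_t),Z)=G_t$, and Theorem 1(b) gives $E_{r-1}(\rho_r)<r$. ∎

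**Proof of Theorem 4:** Use the construction for $\rho_r$, but now let $X=x(Z,k)$ and $Y=y(Z,k)$ with the *same* uniform $k=(c_1,\dots,c_r)$, independent of $Z$. In this proof, $T=(X,Y,Z)$ denotes this source. The pairs $(V_t,Z)$ have the same pmfs as before, so ${\rm mcf}((V_t,G_t),Z)=G_t$ still holds.

Announcing $\theta_1,\dots,\theta_r$ in turn yields the perfect key $k$, so $C_r\ge r$. For any protocol, $K_{\mathcal X}$ and $K_{\mathcal Y}$ are independent given $(T^n,\mathbf F)$. Secrecy and Fano's inequality therefore give
$$H(K_{\mathcal X})-o(n)\le I(K_{\mathcal X}\wedge T^n|Z^n,\mathbf F)\le nr-I(\mathbf F\wedge T^n|Z^n). \tag{15}$$
Thus $C_r=C=r$.

We need a block form of Lemma 1. If $G={\rm mcf}(U,V)$, then for any sequence of rvs $W$,
$$I(W\wedge T^n|U^n)+I(W\wedge T^n|V^n)=o(n)\ \Longrightarrow\ I(W\wedge T^n|G^n)=o(n). \tag{16}$$
To see this, take $i$ uniform and $W'=(i,W,T^{i-1},G_{i+1}^n)$, where $G_{i+1}^n$ lists the values of $G$ on the later letters. The chain rule gives
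$$I\big(W'\wedge T_i|G(T_i)\big)=\tfrac1nI(W\wedge T^n|G^n),\qquad I\big(W'\wedge T_i|U(T_i)\big)\le\tfrac1nI(W\wedge T^n|U^n),$$
and the same inequality for $V$. Now (E5), (3) and the uniform continuity of entropy on a fixed alphabet prove (16).

Suppose that $C_{r-1}=r$. Take protocols with at most $r-1$ messages and rates tending to $r$, padded to the schedule $V_0,\dots,V_{r-1}$. By (15), $I(\mathbf F\wedge T^n|Z^n)=o(n)$. Write $G_t^{(n)}$ and $V_t^{(n)}$ for the $n$ repetitions of $G_t$ and $V_t$. The Markov condition on $F_t$ gives
$$I\big(F^t\wedge T^n|V_t^{(n)},G_t^{(n)}\big)\le I\big(F^{t-1}\wedge T^n|G_{t-1}^{(n)}\big),$$
where the right side is zero for $t=0$. By (16) and induction, $I(F^t\wedge T^n|G_t^{(n)})=o(n)$ for every $t$. In particular, $I(\mathbf F\wedge T^n|S^n)=o(n)$.

Let $W=(\mathbf F,K_{\mathcal X})$. Then $I(W\wedge T^n|X^n,S^n)=o(n)$. Replacing $K_{\mathcal X}$ by $K_{\mathcal Y}$ through Fano's inequality also gives $I(W\wedge T^n|Y^n,S^n)=o(n)$.

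Moreover,
$$G={\rm mcf}\big((X,S),(Y,S)\big)=(S,c_1,\dots,c_{r-1}).$$
Indeed, both pairs determine these bits. Given the bits, $X$ amounts to a vertex of the square and $Y$ to a side through it, and this incidence graph is connected. By (16),
$$I(K_{\mathcal X}\wedge T^n|Z^n,\mathbf F)\le I(W\wedge T^n|Z^n)\le H(G^n|Z^n)+I(W\wedge T^n|G^n)=n(r-1)+o(n).$$
This contradicts (15) and $\frac1nH(K_{\mathcal X})\to r$. ∎
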